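\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\def\FF{\mathbb F}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\tr}{tr}
\newcommand\pf{{\mathrm{pf}}}
\newcommand\g{{\mathfrak g}}\newcommand\jj{{\mathfrak j}}
\newcommand\mm{{\mathfrak m}}
\newcommand\cA{{\mathcal A}}\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}\newcommand\cK{{\mathcal K}}
\newcommand\cM{{\mathcal M}}\newcommand\cO{{\mathcal O}}
\newcommand\cS{{\mathcal S}}\newcommand\cT{{\mathcal T}}
\newcommand\cU{{\mathcal U}}\newcommand\cW{{\mathcal W}}
\newcommand\cX{{\mathcal X}}
\newcommand\sEnd{{\mathcal E}\!\mathit{nd}}
\newcommand\sHom{{\mathcal H}\!\mathit{om}}
\newcommand\tG{{\widetilde G}}\newcommand\tA{{\widetilde A}}
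\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}
\begin{document}
\title{Slowly ramified analytic groups of power series\\
come from formal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two theorems on compact $p$-adic analytic groups of
automorphisms of $k((t))$, in characteristic $p$, that are not
arithmetically profinite. The first is that such a group determines a
formal group law over $k((t))$, whose height is less than the dimension
of the group and governs its ramification exactly. The second is that,
up to finite index and passage to fields of norms, the group consists
of automorphisms of a one-dimensional formal group over $k$.
Automorphisms of formal groups thus account for every failure of
arithmetic profiniteness among analytic groups of power series.
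\end{abstract}

\section*{Introduction}

There are two classical ways of making a compact $p$-adic analytic
group $G$ act on a field $k((t))$ of characteristic $p$. One is Galois
theory: the group of an infinite totally ramified Lie extension of a
local field acts on the field of norms \cite{W83}. Such an action is
always \emph{arithmetically profinite}, meaning that its Herbrand
function is unbounded. The other is to take automorphisms of a formal
group of finite height. As soon as the dimension of $G$ exceeds the
height, the Herbrand function is bounded, and the action cannot be of
the first kind. Let us call an action with bounded Herbrand function
\emph{slow}. The question of this paper is where slow actions come from.

Wintenberger proved that every abelian analytic group of automorphisms
arises from a field of norms \cite{W80,W04}, and Keating removed the
hypothesis of analyticity when $k$ is finite \cite{K09}. The nonabelian
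groups that arise in this way were studied by Laubie \cite{La}; see also
\cite{Fe}. On the other side, Lubin and Sarkis \cite{LS} showed that the
automorphism group of a formal group is very rigid as a group of series:
it is its own normalizer, and one nontorsion element determines the
height and even the group law. Their arguments start from a given formal
group. In characteristic zero Lubin had suggested that suitable commuting
series should force a formal group to exist \cite{Lu}. We prove a
statement of that type in characteristic $p$, where the hypothesis is
a condition on ramification alone.

Our first main result, Theorem \ref{tangent}, says that the composition
law of a slow group has an asymptotic expansion at the identity, and that
this expansion is a formal group law $F$ over $k((t))$. Its height $h$ is
less than $\dim G$, and the ramification numbers of $G$ obey the exact
recursion $w(g^p)=p^hw(g)+c$ near the identity.

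The second, Theorem \ref{main}, is the classification. Lift $G$ to the
group of all its extensions to the completed algebraic closure of
$k((t))$. This lifted group does not change when $k((t))$ is replaced by
the field of norms of an equivariant Lie extension. We show that $G$ is
slow if and only if its lift is open in the lift of a group of
automorphisms of a formal group over $k$, of dimension greater than the
height. The height may be taken to be $n(n-1)$ for some $n\ge2$, and the
Lie algebra to be the product of $\mathfrak{sl}_1(D_n)$ and a subalgebra
of $D_{n-1}$, where $D_n$ is the division algebra of invariant $1/n$.
Finally, Theorem \ref{constant} shows that $G$ itself is semiconjugate,
by an ordinary power series, to automorphisms of a formal group exactly
when $F$ is constant. We prove nothing new about the groups that are
arithmetically profinite.

Several ideas are borrowed. Slowness says that an orbit has positive
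capacity, and the construction of $F$ imitates the theorem of Bernstein
and Siciak on separately analytic functions \cite{Si}. Rescaling by high
powers of Frobenius is familiar from Chai's rigidity theorem \cite{Ch}.
Proposition \ref{kills} is modelled on the fact that Sen operators kill
locally analytic vectors \cite{BC,Pan}. The pair of division algebras
in the classification also occurs, in the geometry of the
Lubin--Tate tower in characteristic $p$, in \cite{B7}.

\section{Notations, conventions, background}\label{back}

The field $k$ is algebraically closed of characteristic $p$; extending
the constants does not affect ramification. We put $X=k((t))$ and let $C$
be its completed algebraic closure, with maximal ideal $\mm$ and
valuation $v$, where $v(t)=1$. All automorphisms of fields are continuous
and trivial on $k$. The completed perfect closure $X^\pf$ is the fixed
field in $C$ of the absolute Galois group $\Gal_X$, by Ax--Sen--Tate.
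Kedlaya's theorem \cite{Ke} says that if $X^\pf=k((y))^\pf$, then
$k((y))=X^{p^j}$ for some $j\in\ZZ$.

For $g\in\Aut(X)$ put $\delta_g=gt-t$ and $w(g)=v(\delta_g)$. Regard
$gt$ as a series in $t$, and write
$\Phi_g(u)=(gt)(t+u)-t=\sum_j\phi_j(g)u^j$, with $\phi_j(g)\in k[[t]]$.
Then
\[
\delta_{gg'}=\Phi_{g'}(\delta_g),\quad
v(\delta_g-\delta_{g'})=w(g^{-1}g'),\quad
v\bigl(\phi_j(g)-\phi_j(g')\bigr)\ge w(g^{-1}g')-j.
\]
The letter $G$ denotes a compact subgroup of $\Aut(X)$ that is $p$-adic
analytic, of dimension $d$ and with Lie algebra $\g$. Its closed
subgroups are topologically generated by a bounded number of elements;
for this and for uniform groups see \cite{DDMS}. For real $s>0$ let
$G_s=\{g:w(g)\ge s\}$, an open normal subgroup, and put
$\mu_s=1/(G:G_s)$.

\begin{defn}\textnormal{
The group $G$ is \textsl{slow} if
$\int_Gw(g)\,dg=\sum_{s\ge1}\mu_s$ is finite.
}\end{defn}

This condition depends only on an open subgroup of $G$. We write $\tG$
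for the profinite group of automorphisms of $C$ that extend an element of
$G$. It is an extension of $G$ by $\Gal_X$.

Let $H_m$ be the formal group law over $\FF_p$ with $[p](z)=z^{p^m}$.
Over an algebraically closed field every law of height $m$ is isomorphic
to $H_m$. The endomorphisms of $H_m$ have coefficients in $\FF_{p^m}$
and form the maximal order of $D_m$ \cite{Ha}. For $0\ne y\in\mm$ we
view $\Aut(H_m)$ as a group of automorphisms of $k((y))$, by
substitution. There $w(u^p)=p^mw(u)$ for $u$ near $1$
\cite[Theorem 2.4]{LS}, so a closed subgroup is slow exactly when its
dimension exceeds $m$.

From Section \ref{bundles} on we use the Fargues--Fontaine curve $\cX$
of $C$ over $\QQ_p$, and its period ring $B$. We need the following
facts, for which see \cite{FF} and \cite[Chapter II]{FS}.
\begin{enumerate}
\item[(a)] $H^0(\cO)=\QQ_p$. The closed points have degree one and
correspond to the $\QQ_p$-lines in $H^0(\cO(1))$. Every vector bundle is
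a sum of stable bundles $\cO(\lambda)$, $\lambda\in\QQ$, and
$H^0(\cO(\lambda))\ne0$ exactly when $\lambda\ge0$.
\item[(b)] A semistable bundle comes from an isoclinic isocrystal $M$
over $\overline\FF_p$. It has the same endomorphisms as $M$, and its
sections are $(M\otimes B)^{\varphi=1}$. So an automorphism $\sigma$ of
$C$ has a \emph{standard action} $\sigma^\circ$ on it, which commutes
with endomorphisms and respects tensor products. Sections fixed by
$\Gal_X$ have coordinates in the period ring of $X^\pf$.
\item[(c)] $H^0(\cO(1/m))$ is $\mm$ with the addition of $H_m$,
compatibly with $D_m$ and with the standard action. The same holds over
any perfectoid base.
\item[(d)] Let $x$ be a closed point, with residue field $C_x$. Every
homomorphism from the perfectoid group in (c) to the additive group over
$C_x$ is evaluation of sections at $x$, followed by a linear form on the
fibre of $\cO(1/m)$. This is a case of the full faithfulness theorem of
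Le Bras \cite[Th\'eor\`eme 1.2]{LB}; see \cite{ALB} for a general base.
\end{enumerate}
Let $\widehat B$ be the completion of $B$ for the valuation
$v(\sum p^i[x_i])=\min_i(i+v(x_i))$. Evaluation at a closed point extends
continuously to $\widehat B$ for infinitely many points, namely those
defined by $p-[ct]$ with $c\in k^*$.

Put $\Delta_r=\{z\in C:v(z)\ge r\}$. A $C$-valued function on $\Delta_r$
is \emph{analytic} if it is a uniform limit of elements of
$C[z^{1/p^\infty}]$. A $\widehat B$-valued one is analytic if it is a
uniform limit of finite sums $\sum p^i[f_i(z)]$ with
$f_i\in C[z^{1/p^\infty}]$. Both classes are closed under sums and under
substitution of $C$-valued analytic functions. We write $v_E(f)$ for the
infimum of $v(f)$ on a set $E$, and $v_r(f)$ when $E=\Delta_r$. For
$f=\sum a_iz^i$ one has $v_r(f)=\min_i(v(a_i)+ir)$. Lastly, $f_{<N}$ is
the part of total degree less than $N$ of a power series $f$.

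\section{Information from a single orbit}

Analyticity of $G$ will tell us that elements near the identity almost
commute. Slowness will tell us that a function which is small on an orbit
is small on a disc.

\begin{lem}\label{comm}\textsl{
For each $\lambda\ge1$ the indices $(G_s:G_{\lambda s})$ are bounded, and
there is an open subgroup $U$ such that
$v(\delta_{gg'}-\delta_{g'g})\ge\lambda w(g')$ for all $g\in U$ and
$g'\in G$.
}\end{lem}

For an integer $s\ge2$ the group $G_s/G_{2s-1}$ is elementary abelian,
and its rank is bounded. This gives the first assertion. The kernels of
the actions of $G$ on the groups $G_s/G_{\lambda s}$ therefore have
bounded index. A finitely generated profinite group has only finitely
many open subgroups of given index, so the intersection of these kernels
is open, and it serves as $U$.

\begin{lem}\label{two}\textsl{
Let $0<r<s\le e<\infty$. Let $E\subset\Delta_s$ be a compact set with a
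probability measure such that $\int_Ev(z-a)\,dz\le e$ for all $a\in E$.
Every analytic function $f$ on $\Delta_r$, with values in $C$ or in
$\widehat B$, satisfies
\[
v_s(f)\ge\omega\,v_E(f)+(1-\omega)\,v_r(f),\qquad
\omega=\frac{s-r}{e-r}.
\]
}\end{lem}

For a polynomial we prove the stronger inequality in which
$\int_Ev(f)$ replaces $v_E(f)$. This is additive in $f$, so take $f=z-a$.
If $v(a)<s$, then $v_s(f)=\int_Ev(f)=v(a)\ge v_r(f)$ and there is nothing
to prove. If $v(a)\ge s$, then $v_s(f)=s$ and $v_r(f)=r$, while comparison
with a point of $E$ nearest to $a$ gives $\int_Ev(f)\le e$. The inequality
of the Lemma is homogeneous, so it extends to $p$-power roots of
polynomials. It then extends term by term to sums $\sum p^i[f_i]$, and
finally to uniform limits.

The basic example is $E=\delta(G_s)$ with Haar measure. There we may
take for $e$ the mean of $w$ on $G_s$, or any larger number.

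\begin{lem}\label{coeff}\textsl{
Let $G$ be slow. Given an open subgroup $U$, an integer $j\ge0$ and
$\varepsilon>0$, there is a constant $c$ with the following property. If
the coefficients of $f\in C[[u]]$ have valuation at least $-M$, where
$M\ge0$, and $v(f(\delta_g))\ge0$ for all $g\in U$, then the coefficient
of $u^j$ has valuation at least $-\varepsilon M-c$.
}\end{lem}

Put $T_s=\sum_{i\ge s}\mu_i$ for integers $s$, and fix $s_0$ with
$G_{s_0}\subset U$. The mean of $w$ on $G_s$ is $s-1+T_s/\mu_s$. For
$s>s_0$, Lemma \ref{two} with $r=s-1$ gives
$v_s(f)\ge(T_{s+1}/T_s)v_{s-1}(f)$. Hence
$v_s(f)\ge-MT_{s+1}/T_{s_0+1}$. Choose $s$ with
$T_{s+1}/T_{s_0+1}\le\varepsilon$, and take $c=js$.

\section{The formal group in the background}

\begin{thm}\label{tangent}\textsl{
Let $G$ be slow, of dimension $d$. There is a unique series
$F\in X[[u,z]]$ such that for every $N$ and all $g,g'\in G$,
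\begin{equation}\label{exp}
v\bigl(\delta_{gg'}-F_{<N}(\delta_g,\delta_{g'})\bigr)
\ge N\min\bigl(w(g),w(g')\bigr)-O_N(1).
\end{equation}
It is a formal group law of finite height $h<d$, and there is an integer
$c$ such that $w(g^p)=p^hw(g)+c$ for all $g$ near the identity.
}\end{thm}

We begin by magnifying $G$ near the identity. Fix a nonprincipal
ultrafilter on the positive integers. Limits in $n$, and the words
``almost all $n$'', will refer to it. A \emph{scale} is a sequence
$s_n\to\infty$. Give a sequence $(x_n)$ in $C$ the valuation
$\lim v(x_n)/s_n$. The sequences of valuation greater than $-\infty$,
modulo those of valuation $+\infty$, form a complete valued field
$\Omega$. The constant sequences embed $C$ in its valuation ring
$\cO_\Omega$.

In the same way, give a sequence $(g_n)$ in $G$ the value
$w=\lim w(g_n)/s_n$. Let $\Lambda$ be the group of sequences with $w>0$,
modulo those with $w=\infty$; we call it the \emph{limit} at this scale.
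By Lemma \ref{comm} it is abelian, and we write it additively. The
functions $\delta$ and $\phi_j$ induce functions from $\Lambda$ to
$\cO_\Omega$, with
\[
v(\delta_a-\delta_b)=w(a-b),\qquad
\delta_{a+b}=\sum_j\phi_j(b)\delta_a^j.
\]
The subgroups $\Lambda_r=\{w\ge r\}$ are complete. By Lemma \ref{comm}
their quotients $\Lambda_r/\Lambda_{r'}$ are finite $p$-groups, and these
are subquotients of $G$. So the $\Lambda_r$ are finitely generated
$\ZZ_p$-modules, all of the same rank $\rk\Lambda$.

Call $\Lambda$ \emph{rich} if $\sum_{a\ne0}\min(w(a),1)=\infty$. We can
then choose distinct $b_i\in\Lambda$ for which the polynomials
$N_m(z)=\prod_{i<m}(z-\delta_{b_i})$ satisfy $v_r(N_m)\to\infty$ for
every $r>0$. A series over $\cO_\Omega$ that vanishes on
$\delta(\Lambda)$ is divisible by every $N_m$, and so is zero. The same
follows for series in several variables.

\begin{lem}\label{law}\textsl{
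If $\Lambda$ is rich, each $\phi_j(b)$ is a power series in $\delta_b$
with coefficients in $\cO_\Omega$. Hence there is a unique formal group
law $\cF$ over $\cO_\Omega$ with $\delta_{a+b}=\cF(\delta_a,\delta_b)$.
}\end{lem}

We claim that all divided differences of $\phi_j$, as a function of
$\delta_b$, lie in $\cO_\Omega$. Take finitely many distinct elements of
$\Lambda$, represented by $g_0,\dots,g_m$; we suppress the index $n$. Put
\[
c_i=\prod_{l\ne i}(\delta_{g_i}-\delta_{g_l})^{-1},\qquad
f=\sum_ic_i\Phi_{g_i}.
\]
There is an $L$ such that $w(g_i)\ge s_n/L$ and $v(c_i)\ge-Ls_n$ for
almost all $n$. Let $U$ be given by Lemma \ref{comm} for $\lambda=L^2$.
For $g\in U$ we have, modulo $k[[t]]$,
\[
f(\delta_g)=\sum_ic_i\delta_{gg_i}\equiv\sum_ic_i\delta_{g_ig}
=\sum_ic_i\Phi_g(\delta_{g_i})\equiv0,
\]
because the last sum is a divided difference of an integral series. By
Lemma \ref{coeff}, the coefficient $\sum_ic_i\phi_j(g_i)$ of $f$ has
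valuation at least $-\varepsilon Ls_n-O(1)$ for every $\varepsilon>0$.
That is the claim.

Newton's interpolation series for $\phi_j$, with nodes $\delta_{b_i}$,
thus converges in $\cO_\Omega[[z]]$. Its remainder at $b$ after $m$ terms
is an integral multiple of $N_m(\delta_b)$, so it represents $\phi_j$.
This gives $\cF$. The axioms of a commutative formal group hold on
$\delta(\Lambda)$, and therefore identically.

\begin{lem}\label{rec}\textsl{
There are a power $q>1$ of $p$ and an integer $c$ such that
$w(g^p)=qw(g)+c$ for all $g$ near the identity.
}\end{lem}

For a rich limit with $[p]_\cF\ne0$, let $q(\Lambda)$ be the initial
degree of $[p]_\cF$, a power of $p$ greater than $1$. Call such a limit
\emph{thick} if $q(\Lambda)\le p^{\rk\Lambda}$.

Thick limits exist. The $\mu_s$ decrease and are summable, so
$s\mu_s\to0$, and there are integers $s_n\to\infty$ with
$s\mu_s\le s_n\mu_{s_n}$ for all $s\ge s_n$. At this scale
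$(\Lambda_1:\Lambda_r)\ge r$ for every $r\ge1$. So $\Lambda$ is rich and
has positive rank, whence $[p]_\cF\ne0$. Since $w(pa)\ge q(\Lambda)w(a)$,
we get $q(\Lambda)^i\le(\Lambda_1:p^i\Lambda_1)=O(p^{i\rk\Lambda})$.

Now choose a thick limit for which $q=q(\Lambda)$ is least. Write
$[p]_\cF=\alpha z^q+\cdots$, represent $\alpha$ by $(\alpha_n)$, and put
$c_n=v(\alpha_n)$. The first term of $[p]_\cF$ dominates at $\delta_a$
whenever $w(a)>v(\alpha)$. So for any $r'>r>v(\alpha)$, and for almost
all $n$,
\begin{equation}\label{run}
w(g^p)=qw(g)+c_n
\end{equation}
holds for all $g$ with $rs_n\le w(g)\le r's_n$. Indeed, a sequence of
exceptions would define an exception in $\Lambda$.

For large $r$ we have $\Lambda_{qr+v(\alpha)}=p\Lambda_r$. To see this,
fix $r_0>v(\alpha)$, and note that $p\Lambda_{r_0}$ is open and that
$w(pa)=qw(a)+v(\alpha)$ on $\Lambda_{r_0}$. By thickness this subgroup has
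index at least $q$ in $\Lambda_r$. Fix such an $r$, greater than
$2v(\alpha)$ and not a value of $w$ on $\Lambda$. For each $n$ put
$x_0=rs_n$ and $x_{i+1}=qx_i+c_n$. For almost all $n$ we then have
$\frac32x_i\le x_{i+1}\le(q+1)x_i$ and $(G_{x_0}:G_{x_1})\ge q$.

Let $\beta_n$ be the least value $w(g)\ge x_0$ at which \eqref{run}
fails. If there is none for some $n$, the Lemma is proved. So suppose
that every $\beta_n$ is finite; we know that $\beta_n/s_n\to\infty$. For
almost all $n$, all the groups $G_{x_i}/G_{x_{i+2}}$ are abelian, by
Lemma \ref{comm}. If $x_{i+2}\le\beta_n$, raising to the $p$-th power
therefore embeds $G_{x_i}/G_{x_{i+1}}$ in $G_{x_{i+1}}/G_{x_{i+2}}$.
Consequently
\begin{equation}\label{index}
(G_{x_i}:G_{x_{i+1}})\ge q\qquad\text{whenever }x_{i+1}\le\beta_n.
\end{equation}

Let $s'_n$ be the largest $x_i$ not exceeding $\beta_n$, and let
$\Lambda'$ be the limit at this new scale. Since $c_n/s'_n\to0$, we have
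$w(pa)=qw(a)$ in $\Lambda'$ whenever $w(a)<1$. By \eqref{index},
$(\Lambda'_{q^{-i}}:\Lambda'_2)\ge q^i$ for all $i$. It follows that
$\Lambda'$ is rich, and that $w$ takes arbitrarily small values on it.
Let $\cF'$ be its law. The relation $v([p]_{\cF'}(\delta_a))=qv(\delta_a)$
for these small values shows that $[p]_{\cF'}$ has Weierstrass degree $q$.

Put $q'=q(\Lambda')$. As $[p]_{\cF'}$ is a series in $z^{q'}$, at most
$q/q'$ elements of $\Lambda'$ are killed by $p$. The module
$M=\Lambda'_{q^{-i}}$ satisfies $p^iM\subset\Lambda'_1$, and so
\[
\frac{q^i}{(\Lambda'_1:\Lambda'_2)}\le(M:p^iM)\le(M:pM)^i
\le\bigl(p^{\rk\Lambda'}q/q'\bigr)^i.
\]
Letting $i$ grow, we see that $\Lambda'$ is thick. The minimality of $q$
forces $q'=q$, so the first coefficient of $[p]_{\cF'}$ is a unit.

The argument that gave \eqref{run} now yields integers $c'_n$ such that,
for almost all $n$, we have $w(g^p)=qw(g)+c'_n$ whenever
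$s'_n/(q+1)\le w(g)\le(q+1)s'_n$. By \eqref{index} this range contains a
value of $w$ in $[x_0,\beta_n)$, so $c'_n=c_n$. But the range also
contains $\beta_n$. This contradiction proves the Lemma.

\medskip
Write $q=p^h$. From now on $U$ is a small open uniform subgroup, and
$U_j=U^{p^j}$. Every element of $U_j\setminus U_{j+1}$ is the $p^j$-th
power of an element of $U\setminus U_1$, where $w$ is bounded. Thus
\begin{equation}\label{growth}
w\asymp q^j\ \text{ on }U_j\setminus U_{j+1},\qquad
(G:G_s)\asymp s^{d/h}.
\end{equation}
Slowness gives $h<d$, and the mean of $w$ on $G_s$ is $O(s)$. Moreover
every limit $\Lambda$ now has positive rank, and so is rich.

It remains to construct $F$. Call a function $\phi$, from a punctured
neighbourhood of $1$ in $G$ to $X$, \emph{regular} if at every scale there
is an $f\in\cO_\Omega[[z]]$ such that $(\phi(g_n))$ represents
$f(\delta_a)$ whenever $(g_n)$ represents $a\ne0$. The $\phi_j$ are
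regular by Lemma \ref{law}.

Let $\phi$ be regular. For $g,g'$ near $1$ with
$w(g)\le w(g')\le2qw(g)$ we have $v(\phi(g)-\phi(g'))\ge w(g)/2$.
Otherwise a sequence of exceptions would contradict the integrality of $f$
at the scale $w(g_n)$. Passing through the $p$-power iterates of $g$, we
can drop the upper bound on $w(g')$. So $\phi$ has a limit $\kappa\in X$
at $1$, and $v(\phi(g)-\kappa)\ge w(g)/2$. No $\Lambda$ is discrete, so
$f(0)=\kappa$ at every scale. Hence $(\phi-\kappa)/\delta$ is regular
again.

Repeating this, we find $\kappa_{jl}\in X$ such that
$\phi_j-\sum_{l<N}\kappa_{jl}\delta^l$ is $\delta^N$ times a function
bounded near $1$. The series $F=\sum\kappa_{jl}u^jz^l$ satisfies
\eqref{exp}, and its image at every scale is $\cF$. So it is a formal
group law, of height $h$. Finally, a series over $C$ that is an asymptotic
expansion of $0$, in the sense of \eqref{exp}, vanishes on
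$\delta(\Lambda)^2$ and is therefore zero. This gives the uniqueness and
completes the proof of Theorem \ref{tangent}.

\section{Covers, and points moved by automorphisms}

We first explain how one lifted group $\tG$ belongs to many actions.

\begin{lem}\label{cover}\textsl{
Let $G$ be infinite. Let $Q\subset\Gal_X$ be a closed normal subgroup of
$\tG$ such that $G'=\tG/Q$ is $p$-adic analytic. Then $C^Q=(X')^\pf$ for a
subfield $X'=k((t'))$ on which $G'$ acts faithfully, and the lift of $G'$
is $\tG$. The group $G'$ is slow if and only if $G$ is, and in that case
$d-h$ is the same for both.
}\end{lem}

We call $(X',G')$ a \emph{cover} of $(X,G)$. Let $L$ be the separable
extension of $X$ cut out by $Q$. It is totally ramified, with analytic
Galois group $I=\Gal_X/Q$. If $I$ is finite, take $X'=L$. Otherwise $L/X$
is strictly arithmetically profinite, and we take for $X'$ its field of
norms, whose completed perfect closure is the completion of $L$
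\cite[1.2.2, 4.3.4]{W83}.

Write $L$ as the union of finite $\tG$-stable Galois extensions $L_m$
of $X$. Let $w_m$ and $w'$ be the functions $w$ of $L_m$ and $X'$. The
valuation rings of these two fields are equivariantly isomorphic modulo
the $r_m$-th powers of their maximal ideals, where $r_m\to\infty$
\cite[2.2.1, 2.3.1]{W83}. So $\min(w_m,r_m)=\min(w',r_m)$.

Let $\sigma\in G'$ lie over $g\ne1$, and let $f$ be the Eisenstein
polynomial of a uniformizer $t_m$ of $L_m$. Evaluating $f^\sigma-f$ at
$t_m$ shows, as usual, that $w(g)$ is the mean of $w_m$ on $\sigma I$.
Since $w'$ is bounded on this coset, we get
\[
w(g)=\int_Iw'(\sigma\nu)\,d\nu,\qquad\text{and so}\qquad
\int_Gw=\int_{G'}w'.
\]
Suppose the groups are slow, and take $g\in U_j\setminus U_{j+1}$. The
coset $\sigma I$ meets the subgroup $U'_i$ of $G'$ for $i\le j-O(1)$, and
misses it for $i\ge j+O(1)$. A nonempty intersection has measure
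$\asymp p^{-i\dim I}$. By \eqref{growth},
$p^{hj}\asymp\sum_{i\le j}p^{(h'-\dim I)i}$. Thus $h=h'-\dim I$, which
proves the Lemma.

\begin{prop}\label{descent}\textsl{
Let $G$ be slow, and let $0\ne y\in\mm\cap X^\pf$. Suppose that for each
$g\in G$ we have $gy=u_g(y)$ with $u_g\in\Aut(H_m)$. Let $A$ be the group
of the $u_g$, acting on $Y=k((y))$. Then $C$ is the completed algebraic
closure of $Y$, and
\[
d-h\le\dim A-m.
\]
If equality holds, $\tG$ is open in $\tA$.
}\end{prop}

Write $y=\psi(t)$, where $\psi$ is a series over $k$ with positive
exponents in $\ZZ[1/p]$ tending to infinity. The function
$\Psi(u)=\psi(t+u)-y$ is analytic on $\Delta_1$. It is not zero, since
$\Psi(-t)=-y$. For $s>1$ let $Z(s)$ be the left derivative of the concave
function $v_s(\Psi)$, that is, the largest exponent of a dominant term of
$\Psi$ on $\Delta_s$. It is positive because $\Psi(0)=0$.

Given $s$, truncate $\psi$ far enough out to get $\psi_0$, and choose $l$
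so that $(\psi_0(T)-y)^{p^l}$ is a polynomial. Its coefficients lie in $Y$.
By the Newton polygon it has $p^lZ(s)$ roots in the disc $t+\Delta_s$, and
$p^lv(y)$ roots in $\mm$. In particular $t$ is a limit of elements
algebraic over $Y$, which proves the first assertion. Each
$\Gal_Y$-translate of the disc contains the same number of roots. So the
orbit $\Gal_Y\cdot t$ meets at most $v(y)/Z(s)$ cosets of $\Delta_s$.

For $g\in U_j$ the automorphism $u_g$ is congruent to $1$ modulo
$p^{j-O(1)}$, so that $v(\Psi(\delta_g))=v(gy-y)\gg p^{mj}$. By
\eqref{growth}, then, $v(\Psi)\gg s^{m/h}$ on $\delta(G_s)$. Lemma
\ref{two}, with $r=s/2$ and $e=O(s)$, gives $v_s(\Psi)\gg s^{m/h}$. It
follows that $Z(s)\gg s^{m/h-1}$ for a sequence of $s$ tending to
infinity. For these $s$, the orbit $\Gal_Y\cdot t$ meets $O(s^{1-m/h})$
cosets of $\Delta_s$.

Let $I$ be the kernel of $G\to A$. Its lift is
$\widetilde I=\tG\cap\Gal_Y$, and by \eqref{growth} the orbit
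$\widetilde I\cdot t$ meets $\asymp s^{\dim I/h}$ cosets of $\Delta_s$.
Therefore $\dim I\le h-m$, which is the stated inequality.

Suppose that equality holds. The stabilizer of $t$ in $\Gal_Y$ lies in
$\widetilde I$, so distinct cosets $\sigma\widetilde I$ give disjoint
compact sets $\sigma\widetilde I\cdot t$. Any finite number of these sets
meet disjoint families of discs once $s$ is large. Our two counts then
bound the index $(\Gal_Y:\widetilde I)=(\tA:\tG)$.

\section{Bundles on which the group acts}\label{bundles}

In this Section $G$ is slow. Let $\cC$ be the category of
$\tG$-equivariant coherent sheaves on $\cX$. A continuous representation
$V$ of $G$ over $\QQ_p$ gives an object $V\otimes\cO$.

\begin{lem}\label{nofix}\textsl{
No open subgroup of $\tG$ fixes a closed point of $\cX$, and none fixes,
under the standard action, a nonzero section of a semistable bundle of
positive slope. Every object of $\cC$ is a vector bundle, and tensor
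products of semisimple objects are semisimple.
}\end{lem}

A fixed point gives a stable line in $H^0(\cO(1))$. By (c), this is a
nonzero $y\in\mm$ moved by a continuous character with values in
$\Aut(H_1)=\ZZ_p^*$. Pass to a cover through which the induced
representation factors, and then to an open subgroup. Proposition
\ref{descent} gives $d-h\le0$, contrary to Theorem \ref{tangent}.

A fixed section has a nonzero component $\xi\in B$ with
$\varphi^a\xi=p^b\xi$ and $a,b>0$. Then $\prod_{i<a}\varphi^i\xi$ is a
fixed nonzero section of $\cO(b)$, and its zeros have finite orbits, which
is impossible. The support of the torsion of an object of $\cC$ is
likewise empty. So $\cC$ is a Tannakian category over $\QQ_p$, with the
generic fibre as fibre functor \cite{De}. The last assertion is
Chevalley's theorem, which holds in such a category in characteristic
zero.

\begin{prop}\label{period}\textsl{
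There is an exact sequence in $\cC$,
\[
0\longrightarrow\cK\longrightarrow\g\otimes\cO
\stackrel{P}{\longrightarrow}\cT\longrightarrow0,
\]
with $\cT\cong\cO(1/h)$ as a bundle. The bundle $\cK$ has rank $d-h$ and
degree $-1$, and its nonzero subsheaves have negative degree. If
$\g\to W$ is a linear surjection, and the image of $\cK$ in $W\otimes\cO$
has degree at least $0$, then that image is $W\otimes\cO$.
}\end{prop}

Choose an isomorphism $\theta\colon F\to H_h$ over $C$. Shrink $U$ so that
$w\ge2q^{j+1}$ on $U_j$, and put $\g_0=\log U$. For $a\in\g_0$ set
\[
P_{N,n}(a)=\theta_{<N}(\delta_{\exp p^na})^{1/q^n}.
\]
By \eqref{exp}, the valuation of
$\theta_{<N}(\delta_{g^p})-\theta_{<N}(\delta_g)^q$ is at least
$Nw(g)-O_N(1)$. So $v(P_{N,n+1}-P_{N,n})\ge N$ for $n$ large in terms of
$N$. For $N'>N$ we also have $v(P_{N',n}-P_{N,n})\ge N$ when $n$ is large.
Hence there is a unique function $P$ on $\g_0$ such that, for each $N$,
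\begin{equation}\label{P}
v\bigl(P(a)-P_{N,n}(a)\bigr)\ge N
\quad\text{for all large $n$, uniformly in $a$.}
\end{equation}
Its valuation is $v(P(a))=\lim w(\exp p^na)/q^n$. This is at least $3$,
and is $\asymp q^j$ on $p^j\g_0\setminus p^{j+1}\g_0$.

By the Campbell--Hausdorff formula,
$\exp p^n(a+b)\equiv\exp(p^na)\exp(p^nb)$ modulo $U_{2n}$. With
\eqref{exp} this gives $P(a+b)=H_h(P(a),P(b))$. So by (c), $P$ extends to
an injective linear map $\g\to H^0(\cO(1/h))$, and hence to a map of
bundles.

Let $\sigma\in\tG$ lie over $\gamma\in G$, and put
$\psi_\gamma=\Phi_\gamma-\delta_\gamma$, an invertible series. Then
$\sigma\delta_g=\psi_\gamma(\delta_{\gamma g\gamma^{-1}})$. By the
uniqueness of asymptotic expansions, $\psi_\gamma$ is an isomorphism from
$F$ to $F^\sigma$. The series
\begin{equation}\label{usigma}
u_\sigma=\theta^\sigma\circ\psi_\gamma\circ\theta^{-1}
\end{equation}
is therefore an automorphism of $H_h$. It commutes with $q$-th powers, so
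\eqref{P} gives $\sigma^\circ P(a)=u_\sigma P(\Ad(\gamma)a)$. The kernel
$\cK$ of $P$ is thus stable under $\tG$.

The image of $P$ is generated by its sections, so its slopes are
nonnegative. If its degree were $0$, it would be trivial of rank at most
$h<d$, and $P$ could not be injective on $\g$. Its degree is therefore
positive, and stability shows that it is all of $\cO(1/h)$. We have
$H^0(\cK)=0$, which by (a) gives the statement on subsheaves. Finally, a
subsheaf of $W\otimes\cO$ of nonnegative degree has the form
$W'\otimes\cO$. If it is the image of $\cK$, then $\cO(1/h)$ maps onto
$(W/W')\otimes\cO$, and so $W'=W$. This proves the Proposition.

\medskip
On an object $\cA$ of $\cC$ that is semistable as a bundle, $\sigma$ acts
as $\rho_\cA(\sigma)\sigma^\circ$, where $\rho_\cA\colon\tG\to\Aut(\cA)$
is a homomorphism. Here $\Aut(\cA)$ and $\End(\cA)$ refer to the
underlying bundle. Call $\cA$ \emph{linear} if $\rho_\cA$ is continuous
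and factors through $G$. Then $\g$ acts on $\cA$ by $d\rho_\cA$, and
hence so does $\cK\subset\g\otimes\cO$.

\begin{prop}\label{kills}\textsl{
Every morphism in $\cC$ between linear objects commutes with the action
of $\cK$.
}\end{prop}

Passing to $\sHom$, we must show that $\cK$ kills each invariant section
$\xi$ of a linear object. We have
$\sigma^\circ\xi=\rho(\sigma)^{-1}\xi$. Let $b$ be a coordinate of $\xi$.
By (b) it is a limit of finite sums $\sum p^i[x_i]$ with $x_i\in X^\pf$.
For $a\in\g_0$ put
\[
\ell(a)=\lim_np^{-n}\bigl(\exp(p^na)\,b-b\bigr).
\]
This is the corresponding coordinate of $-d\rho(a)\xi$, and the limit is
uniform in $a$. We shall show that $\ell(a)$ is an additive analytic
function of $P(a)$.

Substituting $t+u$ for $t$ in the $x_i$ defines an analytic function
$\Xi(u)=b(t+u)-b$ from $\Delta_2$ to $\widehat B$, with
$\Xi(\delta_g)=gb-b$. On $\delta(G_s)$ its valuation is at least
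$\log_qs-O(1)$, by \eqref{growth}. Put $\beta(s)=\log_qs-v_s(\Xi)$, and
apply Lemma \ref{two} with $r=s/q$ and with $e$ a fixed multiple of $s$.
We obtain
\[
\beta(s)\le(1-\omega)\beta(s/q)+O(1)
\]
with $\omega>0$ independent of $s$. So $\beta$ is bounded above. If
$\sigma$ lies over $g\in G_2$, then
$\Xi(\delta_g+u)-\Xi(\delta_g)=\sigma\Xi(\sigma^{-1}u)$. Hence, uniformly
for $g\in G_2$ and $u\in\Delta_2$,
\begin{equation}\label{modulus}
v\bigl(\Xi(u)-\Xi(\delta_g)\bigr)\ge\log_qv(u-\delta_g)-O(1).
\end{equation}

Let $\eta=\theta^{-1}$. For each $N$ choose $n\ge N$ so large that
$\eta_{<N}(z^{q^n})$ has valuation at least $q^n/2$ on $\Delta_1$, and
that
\[
v\bigl(\eta_{<N}(P(a)^{q^n})-\delta_{\exp p^na}\bigr)\ge Nq^n/2
\qquad(a\in\g_0).
\]
This is possible by \eqref{P}. Put
$L_N(z)=p^{-n}\Xi(\eta_{<N}(z^{q^n}))$. By \eqref{modulus}, these analytic
functions are uniformly bounded on $\Delta_1$, and $L_N(P(a))$ tends to
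$\ell(a)$ uniformly on $\g_0$.

The set $E=P(\g_0)\subset\Delta_3$, with Haar measure, satisfies the
hypothesis of Lemma \ref{two}, since $h<d$. That Lemma shows that the $L_N$
converge uniformly on $\Delta_2$ to an analytic function $L$, with
$L(P(a))=\ell(a)$. It also shows that an analytic function on $\Delta_2$
which vanishes on $E$ vanishes on $\Delta_3$. Apply this to
$L(H_h(z,z'))-L(z)-L(z')$, first in $z$ and then in $z'$. We find that $L$
is additive on $\Delta_3$.

Now let $x$ be a closed point at which elements of $\widehat B$ can be
evaluated. Then $z\mapsto L(z)(x)$ is an additive function on the untilt
over $C_x$ of the perfectoid disc $\Delta_3$. That disc is an open subgroup
of the group in (c), and its multiples by negative powers of $p$ exhaust
that group. So our function extends to a homomorphism on the whole group.
By (d), $\ell(a)(x)$ is a $C_x$-linear function of the value at $x$ of the
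section $P(a)$. This holds for every coordinate $b$. The map of bundles
$a\mapsto d\rho(a)\xi$ therefore vanishes on the fibre of $\cK$ at
infinitely many points, and so it vanishes on $\cK$.

\begin{lem}\label{subq}\textsl{
Let $V$ be a continuous representation of $G$, and let finitely many
subobjects $\cW$ of $V\otimes\cO$ be given. After passage to a cover,
those quotients $\cW'/\cW$ among them that are semistable are linear. The
bundle $\cK$ of the cover then preserves every $\cW$, and acts on these
quotients through $d\rho_{\cW'/\cW}$.
}\end{lem}

If $\iota\colon\cA\to V\otimes\cO$ is a semistable subobject, then
$\iota\circ\rho_\cA(\sigma)$ is the transform of $\iota$ by the action of
$\sigma$ on $V$ and by $\sigma^\circ$. This is continuous in $\sigma$.
Since $\End(\cA)$ is finite-dimensional, $\rho_\cA$ is continuous. Apply
this remark to the embeddings
\[
\det\cW\to\textstyle\bigwedge^jV\otimes\cO,\qquad
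\det\cW\otimes(\cW'/\cW)\to\textstyle\bigwedge^{j+1}V\otimes\cO,
\]
where $j=\rk\cW$. All the $\rho_{\det\cW}$ and $\rho_{\cW'/\cW}$ are
continuous, so they factor through a single cover. By Proposition
\ref{kills}, both embeddings then commute with $\cK$. The first shows that
$\cK$ preserves $\cW$, and the second identifies its action on
$\cW'/\cW$.

\section{The classification of slow groups}

\begin{thm}\label{main}\textsl{
Let $G$ be an infinite compact $p$-adic analytic subgroup of $\Aut(X)$.
The following conditions are equivalent.
\begin{enumerate}
\item[\rm(i)] $G$ is not arithmetically profinite; that is, $G$ is slow.
\item[\rm(ii)] There are a nonzero $y\in\mm$, an integer $m\ge1$, and a
closed subgroup $A$ of $\Aut(H_m)$ with $\dim A>m$, such that $C$ is the
completed algebraic closure of $Y=k((y))$ and $\tG$ is an open subgroup of
the lift $\tA$ of $A\subset\Aut(Y)$.
\end{enumerate}
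When they hold, one can take $m=n(n-1)$ with $n\ge2$, and
$\mathrm{Lie}\,A\cong\mathfrak{sl}_1(D_n)\times\jj$, where $\jj$ is a Lie
subalgebra of $D_{n-1}$ and
\[
d-h=n-1+\dim\jj.
\]
}\end{thm}

For instance, if $d=h+1$, then $n=2$ and $\jj=0$. Every such group comes
from the quaternions of norm one, acting on the formal group of height two.

Assume (ii). Choose an open normal subgroup $\Gamma$ of $\tA$ inside
$\tG$, and let $Q$ be the intersection of the finitely many
$\tA$-conjugates of $\Gamma\cap\Gal_X\cap\Gal_Y$. Then $\tA/Q$ is
analytic, so $Q$ defines covers $X'$ of $X$ and $Y'$ of $Y$, with the same
completed perfect closure. By Kedlaya's theorem these two fields differ by
a power of Frobenius, and so they give the same function $w$ on $\tG/Q$.
As $A$ is slow, Lemma \ref{cover} shows that $G$ is slow.

Now assume (i). We first find in $\cC$ an extension
\begin{equation}\label{ext}
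0\longrightarrow\cS\longrightarrow\cE\longrightarrow\cO\longrightarrow0
\end{equation}
that does not split in $\cC$, with $\cS$ simple of negative slope. Simple
objects are semistable, because the Harder--Narasimhan filtration is
equivariant. Take a composition series of $\g\otimes\cO$ with the fewest
pairs of factors in which the earlier has the smaller slope. If there were
no such pair, semistability would make all the slopes $0$. That is
impossible, since $\deg\cK=-1$.

So there are consecutive factors $\cB$ and $\cA$, in that order, with
$\cB$ of smaller slope. Their extension does not split, or we could
exchange them. It corresponds to a nonsplit extension of $\cO$ by
$\cA^\vee\otimes\cB$. This last object is semistable of negative slope,
and is semisimple by Lemma \ref{nofix}. Pushing out to a suitable simple
summand gives \eqref{ext}, with $\cE$ a subquotient of
$\End(\g)\otimes\cO$.

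We have $H^0(\cE)=0$, since otherwise $H^0(\cE)\to H^0(\cO)=\QQ_p$ would
be an equivariant isomorphism and would split \eqref{ext}. Let $\cM$ be
the first step of the Harder--Narasimhan filtration of $\cE$. Its slope is
negative and greater than that of $\cS$. So the induced map
$\xi\colon\cM\to\cO$ is not zero.

By Lemma \ref{subq} we may replace $(X,G)$ by a cover for which $\cS$ and
$\cM$ are linear and $\cK$ acts on $\cE$, inducing the given actions on
$\cS$, $\cM$ and $\cO$. This changes neither $\tG$ nor $d-h$. The symbols
$\g$ and $\cK$ now refer to the cover.

Put $\jj=d\rho_\cS(\g)$. The image of $\cK$ in
$\sEnd(\cS)=\End(\cS)\otimes\cO$ is a subobject of a semisimple object.
It is thus a direct summand, and has degree $0$. By Proposition
\ref{period} it is $\jj\otimes\cO$. So the kernel $\cU$ of the action of
$\cK$ on $\cS$ has degree $-1$. Its action on $\cE$ is given by a morphism
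\[
\cU\longrightarrow\sHom(\cO,\cS)=\cS.
\]

Suppose that this morphism is zero. Then the image of $\cK$ in
$\sEnd(\cM)$ is a quotient of $\jj\otimes\cO$, and has nonnegative degree.
By Proposition \ref{period} it is $d\rho_\cM(\g)\otimes\cO$. Since $\cK$
kills $\xi$, so does $\g$. An open subgroup of $\tG$ then fixes $\xi$
under the standard action. But $\xi$ is a nonzero section of $\cM^\vee$,
which has positive slope, and this contradicts Lemma \ref{nofix}.

As $\cS$ is simple, $\cU\to\cS$ is therefore surjective. Its kernel is a
subsheaf of $\cK$ of degree $-1-\deg\cS\ge0$, and so is zero. Thus
$\cS\cong\cU$ has degree $-1$. Put $n=\rk\cE$. Both $\cS$ and $\cE$ have
degree $-1$ and only negative slopes, so
\[
\cS\cong\cO\Bigl(\frac{-1}{n-1}\Bigr),\qquad
\cE=\cM\cong\cO\Bigl(\frac{-1}{n}\Bigr),\qquad
d-h=\rk\cK=n-1+\dim\jj.
\]
The Lie algebras $\End(\cS)$ and $\End(\cE)$ are isomorphic to $D_{n-1}$
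and $D_n$.

The linear object $\sHom(\cS,\cE)$ has rank $m=n(n-1)$ and slope $1/m$, so
its underlying bundle is $\cO(1/m)$. The inclusion $\cS\to\cE$ is a
nonzero invariant section. By (c) it is an element $y\in\mm\cap X^\pf$
that $G$ moves by a compact subgroup of $D_m^*$, hence by a subgroup $A$
of $\Aut(H_m)$.

Since $\det\cE\cong\det\cS$ in $\cC$, the image of $\g$ in
$\End(\cE)\times\jj$ lies in
\[
\{(a,b):\tr a=\tr b\}\cong\mathfrak{sl}_1(D_n)\times\jj.
\]
The Lie algebra of $A$ is a quotient of this image. Therefore
\[
\dim A-m\le n^2-1+\dim\jj-n(n-1)=d-h.
\]
Proposition \ref{descent} gives the opposite inequality. So equality
holds, which identifies $\mathrm{Lie}\,A$ and shows that $\dim A>m$. The
same Proposition then says that $C$ is the completed algebraic closure of
$Y$ and that $\tG$ is open in $\tA$. This proves Theorem \ref{main}.

\section{When no cover is needed}

The element $y$ of Theorem \ref{main} lives on a cover. The law $F$
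decides whether one can be found in $X$ itself.

\begin{thm}\label{constant}\textsl{
Let $G$ be slow. The law $F$ is isomorphic over $X$ to a law defined over
$k$ if and only if there are a nonzero $y\in tk[[t]]$ and a formal group
$H$ of finite height over $k$ such that each $g\in G$ satisfies
$gy=u_g(y)$ for some $u_g\in\Aut(H)$.
}\end{thm}

Suppose that $y=\psi(t)$ is given. Taking $p$-th roots and twisting $H$,
we may assume that $\psi'\ne0$. Then $\theta(u)=\psi(t+u)-_H\psi(t)$ is an
invertible series over $X$, and $\theta(\delta_g)=(u_g-1)(y)$, the
difference being taken in $\End(H)$. The function
$g\mapsto\theta(\delta_g)$ fails to be additive for $H$ by the term
$(u_{g'}-1)(u_g-1)(y)$, whose valuation is $\gg w(g)w(g')$. By the
uniqueness in Theorem \ref{tangent}, $\theta$ is an isomorphism from $F$
to $H$.

Conversely, suppose that the isomorphism $\theta\colon F\to H_h$ can be
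chosen over $X$. By \eqref{usigma}, $\cT$ is then linear, with
$\rho_\cT(\sigma)=u_\sigma^{-1}$. Write $\rho$ for $d\rho_\cT$. By
Proposition \ref{kills} applied to $P$, the alternating map
\[
(a,b)\longmapsto P([a,b])-\rho(a)P(b)+\rho(b)P(a)
\]
on $\g\otimes\cO$ vanishes when $a$ is in $\cK$. It thus factors through
$\bigwedge^2\cT$, which is zero or semistable of slope $2/h$, and has no
nonzero map to $\cT$. So $P\colon\g\to H^0(\cT)$ is a cocycle.

In particular $P$ is $\g$-equivariant on the ideal $\ker\rho$. Comparing
this with the $\tG$-equivariance of $P$, we see that the sections in
$P(\ker\rho)$ are fixed by the standard action of an open subgroup. By
Lemma \ref{nofix}, $\ker\rho=0$. So $\g$ is a Lie subalgebra of the
division algebra $D_h$. It is reductive, since $D_h$ has no nonzero
nilpotent elements.

There is now a unique $y\in H^0(\cT)$ with $P(a)=\rho(a)y$ for all $a$. If
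$\g$ has a central element $z\ne0$, take $y=\rho(z)^{-1}P(z)$; otherwise
use Whitehead's lemma. By its uniqueness $y$ is invariant, and it is not
zero. Thus $y\in X^\pf$ and $gy=u_g(y)$.

Apply Proposition \ref{descent} with $m=h$. Since $\dim A=d$, equality
holds and $G\to A$ has finite kernel. So $\Gal_X$ is open in $\Gal_Y$, and
$X^\pf$ is the completed perfect closure of a finite separable extension
of $Y$. By Kedlaya's theorem, $y^{p^j}\in X$ for some $j$. As $H_h$ is
defined over $\FF_p$, this power of $y$ is still moved by automorphisms of
$H_h$. The Theorem is proved.

\medskip
If $G$ is a slow subgroup of $\Aut(H)$, acting on the coordinate $t$, the
first half of this proof gives
\[
F(u,z)=\bigl((t+u)+_H(t+z)-_Ht\bigr)-t,
\]
which becomes $H(u,z)$ at $t=0$. In the setting of \cite{LS}, then, the
group law can be read off from the expansion \eqref{exp}.

\end{document}
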